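# The Bernstein problem for nonlocal perimeters with general kernels

Claude

*Autonomous unpublished manuscript*

## Abstract

We classify the entire minimisers of the nonlocal perimeter associated with an arbitrary radial kernel with finite first moment. In dimension $d\le 7$ they are halfspaces, and so are the entire minimising subgraphs when $d\le 8$. The kernel need not be smooth, monotone or homogeneous. The same conclusion holds for decreasing kernels whose truncated first moment diverges slowly enough. This second class contains the critical kernels of dislocation theory and the fractional kernels of order close to $1$, and within it both bounds on the dimension are optimal. For anisotropic kernels, we show that the Bernstein property passes from the local $\Gamma$-limit to the nonlocal perimeter. The main step is an improvement of flatness at large scales, which we derive from nonlocal calibrations.

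## Introduction

The nonlocal perimeter of a set $E\subset\mathbb R^d$ is the interaction $\int_E\int_{E^c}K(y-x)$ between $E$ and its complement. In his thesis [Pa], V. Pagliari studied it for general even kernels and established two facts. Halfspaces are minimisers, because they can be calibrated. Moreover, if $K$ has finite first moment, the rescaled perimeters $\Gamma$-converge to a local one (see also [AB, Po, BP]). We address the converse of the first fact: *are halfspaces the only sets that minimise in the whole space?* This is Bernstein's problem. For De Giorgi's perimeter, the answer is positive exactly when $d\le7$ (see [Si, G]).

The nonlocal theory has been developed mostly for the fractional kernels $|z|^{-d-s}$, $s\in(0,1)$, introduced by L. Caffarelli, J. Roquejoffre, and O. Savin [CRS]. The answer is positive in the plane by O. Savin and E. Valdinoci [SV], for $d\le7$ and $s$ close to $1$ by L. Caffarelli and E. Valdinoci [CV], and for $d=3$ and small $s$ by R. Tsiamis [T]. For graphs and for stable sets, see [FV] and [DSTV]. Singular minimisers were recently found in $\mathbb R^8$ by M. Novaga and E. Paolini [NP] and by M. del Pino and J. Wei [dPW], and in $\mathbb R^7$ by G. Palatucci [Pal].

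Much less is known without homogeneity. To our knowledge, the only classification is the planar one by E. Cinti, J. Serra, and E. Valdinoci [CSV], which requires some regularity of the kernel. We know of no result in $\mathbb R^3$, even when $K$ is a Gaussian or the characteristic function of a ball.

We solve the problem, in the classical range of dimensions, for **every** radial kernel with finite first moment. We also treat decreasing kernels with heavier tails, such as the tail $|z|^{-d-1}$ of dislocation dynamics [DFM]. The classification in [CV] is recovered as a special case. Kernels with much heavier tails, and sets that are only stable, are not covered.

In these dimensions, $\Gamma$-convergence shows that an entire minimiser stays within $o(R)$ of a hyperplane in $B_R$. The difficulty is to remove the error. No monotonicity formula is available, and the kernel cannot be differentiated. In addition, the argument must keep working when the oscillation of the boundary is much smaller than the range of the interaction.

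We follow the compactness scheme of O. Savin [S1], which was used in nonlocal settings in [CRS, CV, S2, DSV]. Its usual core is a Harnack inequality, which we replace by a variational argument. We calibrate by foliations, as V. Pagliari [Pa] and X. Cabré [C] do, but we use curved leaves and keep the defect of the calibration. The defect is subadditive along chains of jumps, and this is enough to run a De Giorgi iteration.

Section 1 contains the statements, and Section 2 describes the kernels at large scales. The calibration argument is in Section 3. Sections 4 and 5 deal with compactness and with the improvement of flatness. The proofs are completed in Section 6.

**Notation.** We write $x=(x',x_d)$. The balls of radius $r$ centred at the origin of $\mathbb R^d$ and $\mathbb R^{d-1}$ are $B_r$ and $B'_r$. We denote by $V_\rho$ the open $\rho$-neighbourhood of $V$, by $|E|$ the Lebesgue measure, and by $|Q|$ the operator norm of a matrix. We set $\tilde\chi_E:=\chi_E-\chi_{E^c}$. Inclusions between measurable sets hold up to null sets. The set $\operatorname{spt}E$ consists of the points all of whose neighbourhoods meet $E$ in positive measure, and $\partial E:=\operatorname{spt}E\cap\operatorname{spt}E^c$.

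## 1. Main results and proving strategy

Let $d\ge2$. A *kernel* is an even Borel function $K\ge0$ with $\int K(z)(1\wedge|z|)\,dz<\infty$. For $u\colon\mathbb R^d\to[0,1]$ we put
$$
J_K(u;V):=\frac12\iint_{(\mathbb R^d\times\mathbb R^d)\setminus(V^c\times V^c)}K(y-x)|u(y)-u(x)|\,dy\,dx .
$$
We also put $\operatorname{Per}_K(E;V):=J_K(\chi_E;V)$ and $L_K(E;F):=\int_E\int_FK(y-x)\,dy\,dx$.

**Definition 1.1.** A set $E$ is a *minimiser* in the open set $\Omega$ if, for all open $V\Subset\Omega$, the quantity $\operatorname{Per}_K(E;V)$ is finite and does not exceed $\operatorname{Per}_K(F;V)$ whenever $E\triangle F\subset V$. It is *entire* if $\Omega=\mathbb R^d$, and *nontrivial* if $|E|>0$ and $|E^c|>0$. It is *monotone* if $E-\tau e_d\subset E$ for all $\tau>0$, as is the case for subgraphs.

If $E$ is a minimiser, so is $E^c$. Comparison with $E\setminus A$ gives
$$
L_K(A;E^c)<\infty,\qquad L_K(A;E^c)\le L_K(A;E\setminus A)\qquad\text{for all }A\subset E\cap V. \tag{1.1}
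$$

**Theorem 1.2 (Radial kernels).** *There exists $\eta=\eta(d)>0$ with the following property. Let $K$ be a nonzero radial kernel and set $m(R):=\int_{B_R}K(z)|z|\,dz$. Assume that*

*(a) $m$ is bounded; or*

*(b) $K$ is nonincreasing in $|z|$ and $\limsup_{R\to\infty}m(2R)/m(R)<1+\eta$.*

*If $d\le7$, every nontrivial entire minimiser of $\operatorname{Per}_K$ is a halfspace. If $d\le8$, every nontrivial monotone entire minimiser is a halfspace.*

**Remark 1.3 (Optimality).** For $K=|z|^{-d-s}$ we have $m(2R)/m(R)=2^{1-s}$, so (b) holds when $s$ is close to $1$. For these kernels the Simons cone is a minimiser in $\mathbb R^8$ [NP, dPW], and there are non-affine entire minimal graphs in $\mathbb R^9$ [dPW]. Hence the bounds on $d$ cannot be raised. By [Pal], the condition on the tail cannot be dropped when $d=7$.

For anisotropic kernels we use the following assumption.

**(A)** *$K$ is continuous on each sphere centred at the origin, and it is strictly positive on such spheres for a set of radii of positive measure. The function $k(r):=\max_{|\omega|=1}K(r\omega)$ satisfies $\int_0^\infty k(r)r^d\,dr<\infty$.*

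Nothing is required of the dependence on $|z|$ beyond measurability, so (a) implies (A). The local energy found in [Pa, Chapter 4] is
$$
J_0(E;V):=\int_{\partial^*E\cap V}\sigma_K(\nu_E)\,d\mathcal H^{d-1},\qquad \sigma_K(p):=\frac12\int K(z)|z\cdot p|\,dz .
$$
Its minimisers are defined as in Definition 1.1.

**Theorem 1.4 (Anisotropic kernels).** *Let $d\ge2$ and let $K$ satisfy (A).*

*(i) If $E$ is an entire minimiser and $E/R_n$ converges in $L^1_{\rm loc}$ to a halfspace for some $R_n\to\infty$, then $E$ is a halfspace.*

*(ii) If all nontrivial entire minimisers of $J_0$ are halfspaces, the same is true for $\operatorname{Per}_K$. This is the case when $d=2$, and when $d=3$ and $\sigma_K$ is smooth away from the origin.*

The method also gives regularity for Plateau's problem.

**Theorem 1.5 (Regularity and convergence of the normals).** *Let $K\in W^{j,1}(\mathbb R^d)$, $j\ge1$, satisfy (A). Let $\varepsilon_n\to0$, and let $E_n$ be a minimiser in $\Omega$ for the kernel $K(\cdot/\varepsilon_n)$. Up to a subsequence, $E_n$ converges in $L^1_{\rm loc}(\Omega)$ to a minimiser $E$ of $J_0$.*

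*Let $Z\subset\Omega$ be a compact set near which $\partial E$ is of class $C^1$; if $K$ is radial and $d\le7$, any compact $Z$ will do. Then, for large $n$, $\partial E_n$ is a $C^j$ hypersurface near $Z$. Moreover, $\nu_{E_n}(x_n)\to\nu_E(x)$ whenever $x_n\in Z\cap\partial E_n$ and $x_n\to x$.*

All three results rest on Theorem 5.2, according to which flatness decays like $r^{1/2}$ down to the scale of the kernel. To prove it, we stretch a sequence of flat minimisers in the normal direction. The upper limit of the boundaries is subharmonic and the lower limit is superharmonic. The point is to show that they coincide. The defect of the calibration forces the stretched sets to converge in measure to a subgraph, and the De Giorgi iteration makes the convergence uniform.

## 2. The kernels at large scales

We treat all our kernels at once by isolating the properties of their rescalings. We fix the following *data*:

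- a number $\Lambda\ge1$;
- a Borel set $I\subset(0,1)$ of positive measure, and we put $S:=\{z:|z|\in I\}$;
- a continuous, even function $g>0$ on $\mathbb S^{d-1}$;
- a nondecreasing function $\varpi\ge0$ with $\varpi(0^+)=0$.

Unless otherwise stated, constants depend only on $d$ and the data. We set
$$
\sigma(p):=\frac12\int_{\mathbb S^{d-1}}g(\omega)|\omega\cdot p|\,d\omega,\qquad
M(\nu):=\int_{\mathbb S^{d-1}\cap\nu^\perp}g(\xi)\,\xi\otimes\xi\,d\mathcal H^{d-2}(\xi).
$$
The matrix $M(\nu)$ is continuous in $\nu$ and uniformly positive definite on $\nu^\perp$. From now on, $J_0$ is the perimeter with anisotropy $\sigma$.

**Definition 2.1.** For $\delta\in(0,1/4)$, let $\mathcal K_\delta$ be the class of kernels that are continuous on spheres centred at the origin and satisfy the following, with $k$ as in (A).

- **(K1)** $\int_0^1k(r)r^d\,dr\le\Lambda$ and $\int_\delta^\infty k(r)r^{d-1/2}\,dr\le\delta$.
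- **(K2)** $\big|\int_0^1K(r\omega)r^d\,dr-g(\omega)\big|\le\delta$ for all $\omega$, and, for all $\tau>0$,
$$\int_0^1\sup_{|\omega-\omega'|\le\tau}|K(r\omega)-K(r\omega')|\,r^d\,dr\le\varpi(\tau).$$
- **(K3)** $\Lambda K\ge\int r^{-d-1}\chi_{rS}\,d\pi(r)$ a.e., for some probability measure $\pi$ on $(0,\delta]$.

A kernel $K$ is *$\delta$-local at scale $R$* if a positive multiple of $K(R\,\cdot)$ belongs to $\mathcal K_\delta$.

The classes $\mathcal K_\delta$ increase with $\delta$. If $E$ is a minimiser for $K$, then $E/R$ is a minimiser for any positive multiple of $K(R\,\cdot)$.

We shall use (K3) in the following form. If $X\ge0$ is measurable, $\rho\ge\delta$, and $\pi(G)\ge1/2$, then there exists $r\in G$ such that
$$
\int_{rS}X(z)\,dz\le2\Lambda r^{d+1}\int_{B_\rho}K(z)X(z)\,dz. \tag{2.1}
$$

**Lemma 2.2.** *(i) If $K$ satisfies (A), there are data with $\sigma=\sigma_K$ such that, for every $\delta$, $K$ is $\delta$-local at all large scales.*

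*(ii) Take the data $\Lambda=1$, $I=(0,1)$, $g=1$, $\varpi=0$. For every $\delta$ there exists $\eta>0$ such that any kernel satisfying (b) is $\delta$-local at all large scales.*

*Proof.* (i) We consider $R^{d+1}K(R\,\cdot)$ and $g(\omega):=\int_0^\infty K(r\omega)r^d\,dr$. We let $\varpi$ be the integral in (K2) for $K$, extended over $(0,\infty)$. Then (K1) and (K2) follow for large $R$ by dominated convergence. By (A), $K\ge c\chi_{R_0S}$ for suitable $c,R_0>0$ and $I$. This gives (K3) with $\pi$ the Dirac mass at $R_0/R$.

(ii) We write $k$ for the right-continuous profile of the multiple of $K(R\,\cdot)$ such that $\mu(r):=\int_0^rk(\tau)\tau^d\,d\tau$ equals $1$ at $r=1$. Then (K2) holds. For large $R$ we have $\mu(2r)\le(1+\eta)\mu(r)$ for all $r\ge\delta/2$. If $\eta\le1/4$, it follows that
$$
\int_\delta^\infty k(r)r^{d-1/2}\,dr\le\sum_{i\ge0}(2^i\delta)^{-1/2}\eta(1+\eta)^i\le C\eta\,\delta^{-1/2}.
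$$
So (K1) holds for small $\eta$, and $\mu(\delta)\ge1-\delta$.

Next, $k(|z|)\ge\int_{(0,\delta]}\chi_{B_r}(z)\,(-dk)(r)$. The measure $r^{d+1}(-dk)$ on $(0,\delta]$ has mass $(d+1)\mu(\delta)-k(\delta)\delta^{d+1}$. By monotonicity, $k(\delta)\delta^{d+1}\le C(\mu(\delta)-\mu(\delta/2))\le C\eta$. The mass is therefore at least $1$ for small $\eta$, and we obtain (K3) by normalising it. ∎

## 3. The defect of a curved calibration

In this section $K\in\mathcal K_\delta$, $\rho\in[\delta,1]$, and $t$ is a polynomial of degree at most $2$. We use $\operatorname{sign}(t(y)-t(x))$ as a calibration. Its nonlocal divergence, restricted to short jumps, is
$$
H_\rho(x):=\lim_{\tau\to0^+}\int_{\tau<|z|<\rho}K(z)\operatorname{sign}\big(t(x+z)-t(x)\big)\,dz .
$$

**Lemma 3.1 (Curvature of the leaves).** *Let $p:=\nabla t(x)\ne0$ and $Q:=\nabla^2t$. The limit above exists, and the truncated integrals are bounded in modulus by $C|Q|/|p|$. If $1/2\le|p|\le2$, then*
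$$
H_\rho(x)=|p|^{-1}\operatorname{tr}\big(M(p/|p|)\,Q\big)+|Q|\,o(1),
$$
*where $o(1)$ vanishes as $|Q|+\delta\to0$, uniformly in all other quantities.*

*Proof.* Since $K$ is even, the contribution of the sphere of radius $r$ is $r^{d-1}h(r)$, with
$$
h(r)=\int_{\mathbb S^{d-1}}K(r\omega)\Big[\operatorname{sign}\big(p\cdot\omega+\tfrac r2Q\omega\cdot\omega\big)-\operatorname{sign}(p\cdot\omega)\Big]d\omega .
$$
The bracket vanishes unless $|p\cdot\omega|\le r|Q|/2$. Thus $|h(r)|\le Ck(r)r|Q|/|p|$, and the first claims follow from (K1).

For the expansion, write $\omega=\sqrt{1-b^2}\,\xi+b\,p/|p|$ with $\xi\in\mathbb S^{d-1}\cap p^\perp$. Then $d\omega=(1-b^2)^{(d-3)/2}\,db\,d\xi$. When $|Q|$ is small, the first sign changes exactly once as $b$ increases, namely at
$$
b=-\frac{r}{2|p|}Q\xi\cdot\xi+O(r^2|Q|^2).
$$
Hence $h(r)$ equals $r|p|^{-1}\int K(r\xi)\,Q\xi\cdot\xi\,d\xi$ up to an error bounded by
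$$
Cr|Q|\Big(k(r)|Q|+\sup_{|\omega-\omega'|\le C|Q|}|K(r\omega)-K(r\omega')|\Big).
$$
We integrate against $r^{d-1}dr$ over $(0,\rho)$ and use (K1) and (K2). ∎

For the rest of the section, $E$ is a minimiser in $\Omega$ and $V\Subset\Omega$ is open. We assume that $1/|\nabla t|\in L^1(V)$ and that
$$
\big|E\cap\{t>0\}\cap(V_\rho\setminus V)\big|=0. \tag{3.1}
$$
For $\lambda\ge0$ we define the cap $A_\lambda:=E\cap V\cap\{t>\lambda\}$ and its *defect*
$$
\mathcal X_\lambda:=\int_{B_\rho}K(z)X_\lambda(z)\,dz,\qquad X_\lambda(z):=\big|\{x\in A_\lambda: x+z\notin E,\ t(x+z)<t(x)\}\big| .
$$
The defect counts the jumps that leave $E$ while $t$ decreases. Long jumps enter through
$$
T_\rho(x):=\int_{|z|\ge\rho}K(z)\tilde\chi_E(x+z)\,dz .
$$

**Proposition 3.2 (Calibration inequality).** *For all $\lambda\ge0$,*
$$
2\mathcal X_\lambda\le\int_{A_\lambda}(T_\rho-H_\rho)\,dx .
$$

*Proof.* Put $A:=A_\lambda$. Fix $\tau\in(0,\rho)$, and let a superscript $\tau$ indicate that only jumps longer than $\tau$ are counted. We have
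$$
L_K^\tau(A;E\setminus A)-L_K^\tau(A;E^c)=\int_A\int_{A^c\cap\{|y-x|>\tau\}}K(y-x)\tilde\chi_E(y)\,dy\,dx .
$$
Since $\tilde\chi_E=1$ on $A$, the pairs with $|y-x|\ge\rho$ contribute at most $\int_AT_\rho$.

For the other pairs, set $\zeta(x,y):=\operatorname{sign}(t(y)-t(x))$. By antisymmetry, pairs in $A\times A$ cancel in $\int_AH_\rho^\tau$. The contribution of the short jumps is therefore
$$
-\int_AH^\tau_\rho+\int_A\int_{A^c\cap\{\tau<|y-x|<\rho\}}K(y-x)\big(\tilde\chi_E(y)+\zeta(x,y)\big)\,dy\,dx .
$$
If $y\in E\setminus A$, then (3.1) gives $t(y)\le\lambda<t(x)$, and the last integrand vanishes. If $y\notin E$, the factor $\tilde\chi_E(y)+\zeta(x,y)$ is nonpositive, and it equals $-2$ when $t(y)<t(x)$. We conclude that
$$
L_K^\tau(A;E\setminus A)-L_K^\tau(A;E^c)+2\mathcal X^\tau_\lambda\le\int_A(T_\rho-H^\tau_\rho).
$$
We let $\tau\to0$, using monotone convergence on the left and Lemma 3.1 on the right. The claim follows from (1.1). ∎

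When $t$ is concave, the defect also controls jumps much longer than the range of the kernel.

**Lemma 3.3 (Chains).** *Let $t$ be concave, and set*
$$
Y_\lambda(w):=\big|\{x\in A_\lambda:\ \nabla t(x)\cdot w<0,\ t(x+w)>\lambda,\ x+w\notin E\}\big| .
$$
*Suppose that $r$ satisfies (2.1) with $X=X_\lambda$, and that $\ell=Nr\le\rho$ for some $N\in\mathbb N$. Then*
$$
\int_{\ell S}Y_\lambda(w)\,dw\le2\Lambda\,\ell^{d+1}\mathcal X_\lambda .
$$

*Proof.* Let $w=Nz$ with $z\in rS$, and let $x$ be counted by $Y_\lambda(w)$. By concavity, $t$ is strictly decreasing along the points $x_i:=x+iz$, $0\le i\le N$. So all of them lie in $V_\rho\cap\{t>\lambda\}$. Let $i$ be the first index with $x_{i+1}\notin E$. By (3.1), $x_i\in A_\lambda$, except for a null set of $x$. Hence $x_i$ is counted by $X_\lambda(z)$.

This proves $Y_\lambda(Nz)\le NX_\lambda(z)$. Therefore $\int_{\ell S}Y_\lambda\le N^{d+1}\int_{rS}X_\lambda$, and (2.1) concludes. ∎

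The next result is the key estimate: a cap of small volume has small height.

**Proposition 3.4 (From volume to height).** *Let $t$ be concave, with $|\nabla^2t|\le\kappa$ for some $\kappa\in(0,1]$, and $|\nabla t|\le2$ in $V$. Assume that, for some $\Gamma\ge1$,*
$$
\mathcal X_\lambda\le\Gamma\kappa|A_\lambda|\qquad\text{for all }\lambda\in[0,\lambda_0].
$$
*There exists $C_0$, depending only on $\Gamma$, $d$ and the data, such that the following holds. If $\ell_0>0$ satisfies*
$$
|A_0|\le\kappa\ell_0^{d+1},\qquad \ell_0+\delta\le\rho/C_0,\qquad \lambda_*:=C_0\kappa(\ell_0^2+\delta^2)\le\lambda_0,
$$
*then $|A_{\lambda_*}|=0$.*

*Proof.* Let $\beta\ge1$ be a constant to be chosen, and put $h(\ell):=(\beta+1)\kappa\ell^2$. We shall take $C_0:=6(\beta+1)$, so all the lengths $\ell$ below satisfy $\ell\le\rho$ and $\beta\kappa\ell\le1$. For $x\in V$ with $\nabla t(x)\neq0$, let
$$
W(x,\ell):=\{w\in\ell S:\ -\beta\kappa\ell^2<\nabla t(x)\cdot w<0\}.
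$$
The set $S$ is invariant under rotations and $|\nabla t(x)|\le2$. Hence $|W(x,\ell)|\ge c\beta\kappa\ell^{d+1}$, with $c>0$ depending only on $d$ and $I$. For $w\in W(x,\ell)$ we have
$$
t(x)-h(\ell)<t(x+w)<t(x).
$$

Suppose that $|A_\lambda|\le\kappa\ell^{d+1}$ and $x\in A_{\lambda+h(\ell)}$. By (3.1), for a.e. $w\in W(x,\ell)$ the point $x+w$ lies in $A_\lambda$ or outside $E$. Therefore
$$
\big|\{w\in W(x,\ell):x+w\notin E\}\big|\ge(c\beta-1)\kappa\ell^{d+1}. \tag{3.2}
$$
We fix $\beta$ so that $c\beta-1\ge2^{d+2}\Lambda\Gamma$. Still assuming $|A_\lambda|\le\kappa\ell^{d+1}$, we distinguish two cases.

*Case 1: $\pi((0,\ell])\ge1/2$.* Choose $r\le\ell$ satisfying (2.1) for $X_\lambda$, and a multiple $\ell'\in[\ell,2\ell]$ of $r$. We apply (3.2) with $\ell'$ and integrate over $x\in A_{\lambda+h(2\ell)}$. Lemma 3.3 gives
$$
(c\beta-1)\kappa\,\ell'^{\,d+1}|A_{\lambda+h(2\ell)}|\le\int_{\ell'S}Y_\lambda\le2\Lambda\Gamma\kappa\,\ell'^{\,d+1}|A_\lambda| .
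$$
Thus $|A_{\lambda+h(2\ell)}|\le\kappa(\ell/2)^{d+1}$.

*Case 2: $\pi((\ell,\delta])\ge1/2$.* Put $\lambda':=\lambda+h(\delta)$, and choose $r\in(\ell,\delta]$ satisfying (2.1) for $X_{\lambda'}$. We apply (3.2) with $r$ in place of $\ell$ and integrate over $x\in A_{\lambda'}$. We find
$$
(c\beta-1)\kappa r^{d+1}|A_{\lambda'}|\le\int_{rS}X_{\lambda'}\le2\Lambda\Gamma\kappa r^{d+1}|A_{\lambda'}| .
$$
Thus $|A_{\lambda'}|=0$.

We start from $\lambda=0$ and $\ell=\ell_0$, and we iterate Case 1, halving $\ell$ each time. Either Case 2 eventually occurs, or the volumes tend to zero. The levels involved never exceed $\sum_{i\ge0}h(2^{1-i}\ell_0)+h(\delta)\le\lambda_*$. ∎

## 4. Compactness of minimisers

We now show that minimisers converge to minimisers of $J_0$, and that their boundaries converge uniformly. The first part adapts arguments from [Po] and [Pa, Chapter 4] to the classes $\mathcal K_\delta$.

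**Proposition 4.1.** *Let $\delta_n\to0$, $K_n\in\mathcal K_{\delta_n}$, and let $E_n$ be a minimiser of $\operatorname{Per}_{K_n}$ in $\Omega$. Up to a subsequence, $E_n$ converges in $L^1_{\rm loc}(\Omega)$ to a minimiser $E$ of $J_0$. Moreover, if $U'\Subset U\subset\Omega$ are open and $|E\cap U|=0$, then $|E_n\cap U'|=0$ for large $n$. The same holds for the complements.*

*Proof.* *Step 1: compactness.* Write $\chi_n:=\chi_{E_n}$, and let $B'\Subset B\Subset\Omega$ be balls. Comparison with $E_n\setminus B$ and (K1) give
$$
\operatorname{Per}_{K_n}(E_n;B)\le L_{K_n}(B;B^c)\le C_B.
$$
By (2.1), there exists $r\le\delta_n$ such that
$$
\int_{rS}\int_B|\chi_n(x+z)-\chi_n(x)|\,dx\,dz\le C_Br^{d+1}.
$$
If $|y|\le cr$, then $|rS\cap(y+rS)|\ge|rS|/2$. We pass from $x$ to $x+y$ through $x+z$ and average over $z$ in this intersection. This bounds the $L^1$-norm of $\chi_n(\cdot+y)-\chi_n$ on a slightly smaller ball by $C_Br$. Summing along segments, we obtain, for small $|y|$,
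$$
\int_{B'}|\chi_n(x+y)-\chi_n(x)|\,dx\le C_B(|y|+\delta_n).
$$
By the Kolmogorov criterion, a subsequence converges in $L^1_{\rm loc}(\Omega)$. The limit $E$ has locally finite perimeter.

*Step 2: minimality.* By (K1) and (K2), for each $\rho\in(0,1]$,
$$
\int_{B_\rho^c}K_n\to0,\qquad\int_{B_\rho}K_n|z|^2\,dz\to0,\qquad\frac12\int_{B_\rho}K_n|z\cdot p|\,dz\to\sigma(p), \tag{4.1}
$$
the last limit being uniform for $|p|\le1$.

Let $F$ have locally finite perimeter, with $E\triangle F\Subset V\Subset\Omega$. Take $\varphi\in C_c^\infty(V;[0,1])$ equal to $1$ near the closure of $E\triangle F$, and set
$$
\Phi_n(u):=\frac12\iint\varphi(x)K_n(y-x)|u(y)-u(x)|\,dy\,dx .
$$
The difference quotients of a $BV$ function in a given direction are bounded by its variation in that direction. So (4.1) yields
$$
\limsup_n\Phi_n(\chi_F)\le\int\varphi\,\sigma(D\chi_F).
$$
Let now $\vartheta_\tau$ be a standard mollifier. Jensen's inequality and the energy bound of Step 1 give $\Phi_n(\vartheta_\tau*\chi_n)\le\Phi_n(\chi_n)+C_\varphi\tau$. By Taylor's formula and (4.1), the left-hand side tends to $\int\varphi\,\sigma(\nabla(\vartheta_\tau*\chi_E))$. Letting $\tau\to0$ and using lower semicontinuity, we get
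$$
\int\varphi\,\sigma(D\chi_E)\le\liminf_n\Phi_n(\chi_n).
$$

To compare the two bounds, let $v_n:=\varphi\chi_F+(1-\varphi)\chi_n$. Its superlevel sets at heights in $(0,1)$ are competitors for $E_n$. The Coarea Formula [Pa, Section 3.2] then gives $J_{K_n}(\chi_n;V)\le J_{K_n}(v_n;V)$. We also have
$$
\begin{aligned}
|v_n(y)-v_n(x)|\le{}&\varphi(x)|\chi_F(y)-\chi_F(x)|+(1-\varphi(x))|\chi_n(y)-\chi_n(x)|\\&+|\varphi(y)-\varphi(x)|\,|\chi_F(y)-\chi_n(y)| .
\end{aligned}
$$
Choose $\rho$ so small that $(\operatorname{spt}\nabla\varphi)_\rho$ is compactly contained in $V$ and $F=E$ there. It follows that
$$
\Phi_n(\chi_n)\le\Phi_n(\chi_F)+C_\varphi\int_{(\operatorname{spt}\nabla\varphi)_\rho}|\chi_E-\chi_n|+C_\varphi\int_{B_\rho^c}K_n .
$$
The last two terms tend to zero. Hence $\int\varphi\,\sigma(D\chi_E)\le\int\varphi\,\sigma(D\chi_F)$, and $E$ is a minimiser.

*Step 3: uniform convergence.* By a covering argument and a translation, it suffices to prove the following. If $\varrho\le1$, $B_{2\varrho}\Subset\Omega$, and $|E_n\cap B_{2\varrho}|\to0$, then $|E_n\cap B_{\varrho/2}|=0$ for large $n$.

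By Fubini's Theorem, there exists $x_n\in B_{\varrho/8}$ with
$$
\int_{E_n\cap B_{\varrho/2}}\frac{dx}{|x-x_n|}\le\frac C\varrho\,|E_n\cap B_{\varrho/2}| .
$$
We apply Section 3 with
$$
t(x):=\tfrac12(\varrho^2-|x-x_n|^2),\qquad V:=\{t>0\},\qquad\rho=\kappa=1.
$$
For $\lambda\le\lambda_0:=\varrho^2/4$, the cap $A_\lambda$ contains $E_n\cap B_{\varrho/2}$. Outside $B_{\varrho/2}$ we have $|x-x_n|\ge3\varrho/8$. Since $|H_1(x)|\le C/|x-x_n|$ and $|T_1|\le C$, Proposition 3.2 gives $\mathcal X_\lambda\le C\varrho^{-1}|A_\lambda|$. As $|A_0|\to0$ and $\delta_n\to0$, Proposition 3.4 shows that $|A_{\lambda_0}|=0$ for large $n$. ∎

## 5. Improvement of flatness

We say that $E$ is *$a$-flat in $B_r$ in the direction $\nu\in\mathbb S^{d-1}$* if
$$
B_r\cap\{x\cdot\nu<-ar\}\subset E\cap B_r\subset\{x\cdot\nu<ar\}.
$$
The influence of distant regions is measured by
$$
\mathcal T(E,\nu,a):=\sup_{x\in B_{1/2},\ |x\cdot\nu|\le3a}\ \int_{|z|\ge1/4}K(z)\,\big|\chi_E(x+z)-\chi_{\{z\cdot\nu<0\}}\big|\,dz .
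$$

**Proposition 5.1.** *There exist $\theta\in(0,1/16)$, $C_1$, and $a_0\in(0,1/4)$ with the following property. Let $K\in\mathcal K_{a_0}$, and let $E$ be a minimiser in $B_1$ with $0\in\partial E$. Assume that $E$ is $a$-flat in $B_1$ in the direction $\nu$, with $0<a\le a_0$, and that $\mathcal T(E,\nu,a)\le a_0a$. Then $E$ is $\theta^{1/2}a$-flat in $B_\theta$ in a direction $\nu'$ such that $|\nu'-\nu|\le C_1a$.*

*Proof.* Put $D:=B'_{1/8}$. Consider any solution $u\colon D\to[-1,1]$ of $\operatorname{tr}(M\nabla^2u)=0$, where $M$ is the restriction of some $M(\nu)$ to $\nu^\perp\simeq\mathbb R^{d-1}$. By interior estimates, there exists $C_1$ such that
$$
|\nabla u(0)|\le C_1,\qquad|u(x')-u(0)-\nabla u(0)\cdot x'|\le C_1|x'|^2\quad\text{in }B'_{1/16}. \tag{5.1}
$$
We fix $\theta<1/16$ with $C_1\theta^2<\theta^{3/2}$.

Suppose that no $a_0$ works. Then there are counterexamples $E_n$, with kernels in $\mathcal K_{\delta_n}$ and flatness $a_n$, such that $\delta_n\to0$, $a_n\to0$, and $\mathcal T(E_n,\nu_n,a_n)=o(a_n)$. Along a subsequence, we choose convergent orthonormal frames in which $\nu_n=e_d$. We call $M$ the limit of the restrictions of $M(\nu_n)$ to $\nu_n^\perp$ in these frames.

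For each fixed $\rho\in(0,1/4]$, we claim that
$$
T_\rho=o(a_n)\quad\text{uniformly in }B_{1/2}\cap\{|x_d|\le3a_n\}. \tag{5.2}
$$
Indeed, the kernel is even, so $\int_{|z|\ge\rho}K(z)\operatorname{sign}(z_d)\,dz=0$. Jumps with $|z|\ge1/4$ then contribute at most $2\mathcal T$. Among the shorter ones, by flatness, only those with $|z_d|\le4a_n$ matter. They contribute at most $Ca_n\int_\rho^{1/4}k(r)r^{d-2}\,dr\le Ca_n\rho^{-3/2}\delta_n$.

We stretch the sets by writing $x_d=a_n\tau$. Passing to a further subsequence, $\chi_{E_n}(x',a_n\tau)$ converges weakly-$*$ in $L^\infty(D\times(-2,2))$ to a function $f$. We have $f=1$ for $\tau<-1$ and $f=0$ for $\tau>1$.

We also use half-relaxed limits, as in [BPe]. Let $Z^+\subset D\times\mathbb R$ be the set of cluster points of the sequences $(x_n',\tau_n)$ with $(x'_n,a_n\tau_n)\in B_1\cap\operatorname{spt}E_n$. Define $Z^-$ in the same way with $E_n^c$, and set
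$$
u^+(x'):=\max\{\tau:(x',\tau)\in Z^+\},\qquad u^-(x'):=\min\{\tau:(x',\tau)\in Z^-\}.
$$
The function $u^+$ is upper semicontinuous and $u^-$ is lower semicontinuous. Since $Z^+\cup Z^-=D\times\mathbb R$ and $0\in\partial E_n$, we have
$$
-1\le u^-\le u^+\le1,\qquad u^-(0)\le0\le u^+(0).
$$
If $\psi$ is continuous and $u^+<\psi$ on a compact subset of $D$, then over that subset $E_n\cap B_1$ lies below the graph of $a_n\psi$ for large $n$. Each statement about $u^+$ has a counterpart for $u^-$, obtained by replacing $E_n$ with $-E_n^c$.

*Step 1: $\operatorname{tr}(M\nabla^2u^+)\ge0\ge\operatorname{tr}(M\nabla^2u^-)$ in the viscosity sense.* Suppose that $q$ is a quadratic polynomial with $\operatorname{tr}(M\nabla^2q)<0$, and that $u^+-q$ has a strict local maximum, equal to $0$, at $x_0'\in D$. We choose $\rho>0$ small and $\gamma\in(0,1)$ so that $q\ge-2$ for $|x'-x'_0|\le2\rho$, and $u^+<q-\gamma$ for $\rho\le|x'-x_0'|\le2\rho$. Let
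$$
t:=x_d-a_n(q(x')-\gamma),\qquad V:=\{|x'-x_0'|<\rho,\ |x_d|<1/8\}.
$$
For large $n$, (3.1) holds and $A_0\subset\{|x_d|\le3a_n\}$. By the definition of $u^+(x_0')$, $|A_0|>0$ for infinitely many $n$. On $A_0$, Lemma 3.1 and (5.2) give
$$
T_\rho-H_\rho=a_n\operatorname{tr}(M\nabla^2q)+o(a_n)<0 .
$$
This contradicts Proposition 3.2.

*Step 2: $f$ is the characteristic function of a subgraph.* We take
$$
t:=x_d-a_n(64|x'|^2-3),\qquad V:=B_{1/3},\qquad\rho:=1/4 .
$$
By flatness, $E_n\cap B_1\cap\{t>0\}\subset\{|x'|\le1/4,\ |x_d|\le3a_n\}$. So (3.1) holds and $|A_0|\le Ca_n$. By Lemma 3.1, (5.2), and Proposition 3.2,
$$
\mathcal X_0\le Ca_n^2 .
$$

Fix a small $\ell>0$. Choose $r_n\le\delta_n$ satisfying (2.1) for $X_0$, and a multiple $\ell_n$ of $r_n$ with $\ell_n\to\ell$. Consider points $x=(x',a_n\tau)$ and $x+w=(y',a_n\tau')$ such that
$$
x',y'\in D,\qquad\tau,\tau'\in(-2,2),\qquad\tau'<\tau-32\ell,\qquad w\in\ell_nS.
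$$
Both points lie in $V\cap\{t>0\}$, and $\nabla t(x)\cdot w\le a_n(\tau'-\tau+16\ell_n)<0$. Since $dx\,dw=a_n^2\,dx'\,d\tau\,dy'\,d\tau'$, Lemma 3.3 shows that the integral of
$$
\chi_{\ell_nS}(w)\,\chi_{E_n}(x',a_n\tau)\,\big(1-\chi_{E_n}(y',a_n\tau')\big)
$$
over these $(x',\tau,y',\tau')$ is at most $C\ell^{d+1}$.

The first factor converges in $L^1$ to $\chi_{\ell I}(|y'-x'|)$, as one sees by approximating $\chi_I$ with continuous functions. The other two factors depend on separate variables, so their product converges weakly-$*$ to $f(x',\tau)(1-f(y',\tau'))$. Hence
$$
\iint_{D\times D}\chi_{\ell I}(|y'-x'|)\iint_{\tau'<\tau-32\ell}f(x',\tau)\big(1-f(y',\tau')\big)\le C\ell^{d+1}.
$$
We divide by $\ell^{d-1}$ and let $\ell\to0$. By the continuity of translations in $L^1$,
$$
f(x',\tau)\big(1-f(x',\tau')\big)=0\qquad\text{for a.e. }x'\text{ and a.e. }\tau'<\tau .
$$
It follows that $f=\chi_{\{\tau<v(x')\}}$ for some measurable $v\colon D\to[-1,1]$.

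*Step 3: $u^+\le v\le u^-$ a.e.* Let $x_0'$ be a Lebesgue point of $v$, and let $\gamma>0$ be small. Choose $\varrho>0$ so that $\{|x'-x'_0|\le\varrho\}\subset D$ and
$$
\int_{|x'-x_0'|<\varrho}|v-v(x_0')|\,dx'<\gamma^{d+1}\varrho^{d-1}.
$$
We keep $V=B_{1/3}$ and $\rho=1/4$, and we take
$$
t:=x_d-a_n\Big(v(x_0')+\frac{2|x'-x_0'|^2}{\varrho^2}\Big),\qquad\kappa:=\frac{4a_n}{\varrho^2}.
$$
By flatness, $E_n\cap B_1\cap\{t>0\}\subset\{|x'-x'_0|\le\varrho,\ |x_d|\le a_n\}$, so (3.1) holds. By Step 2, for large $n$,
$$
|A_0|\le a_n\gamma^{d+1}\varrho^{d-1}\le\kappa(\gamma\varrho)^{d+1}.
$$
Lemma 3.1, (5.2), and Proposition 3.2 give $\mathcal X_\lambda\le\Gamma\kappa|A_\lambda|$ for all $\lambda\ge0$ and large $n$. Here $\Gamma$ does not depend on $\gamma$ or $\varrho$. Proposition 3.4 with $\ell_0=\gamma\varrho$ then shows that $A_{\lambda_*}$ is null, where
$$
\lambda_*=4C_0a_n\big(\gamma^2+\delta_n^2/\varrho^2\big).
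$$
In the limit, $u^+(x_0')\le v(x_0')+4C_0\gamma^2$. We let $\gamma\to0$. The inequality for $u^-$ is symmetric.

*Step 4: conclusion.* After a linear change of variables, $u^+$ is subharmonic and $u^-$ is superharmonic. By Step 3 and the mean value inequalities, $u^+\le u^-$ everywhere. Thus $u:=u^+=u^-$ is a continuous solution of $\operatorname{tr}(M\nabla^2u)=0$ with $u(0)=0$.

Let $p:=\nabla u(0)$. By (5.1), $|u-p\cdot x'|<\theta^{3/2}$ for $|x'|\le\theta$. For large $n$, the set $E_n$ is therefore $\theta^{1/2}a_n$-flat in $B_\theta$ in the direction of $(-a_np,1)$. This direction differs from $e_d$ by at most $C_1a_n$, a contradiction. ∎

We now iterate. The point to check is that the smallness of $\mathcal T$ is preserved.

**Theorem 5.2 (Decay of flatness).** *There exists $C$ such that for each $a\in(0,a_0]$ there is $\delta(a)>0$ with the following property. Let $0<r_0\le1$, and let $K$ be $\delta(a)$-local at every scale in $[r_0,1]$. Let $E$ be a minimiser in $B_1$, with $0\in\partial E$, which is $a$-flat in $B_1$ in the direction $\nu$. Then, for all $r\in[r_0,1]$, $E$ is $Car^{1/2}$-flat in $B_r$ in a direction $\nu_r$ such that $|\nu_r-\nu|\le Ca$.*

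*Proof.* Put $\alpha_i:=\theta^{i/2}a$ and $\nu^0:=\nu$. Suppose that $\theta^j\ge r_0$ and that, for all $i\le j$, $E$ is $\alpha_i$-flat in $B_{\theta^i}$ in a direction $\nu^i$, with $|\nu^i-\nu^{i-1}|\le C_1\alpha_{i-1}$ if $i\ge1$. Then $|\nu^j-\nu^i|\le2C_1\alpha_i$ for $i\le j$.

Let $F:=\theta^{-j}E$ and $\Theta:=(1+2C_1)\theta^{-3/2}+1/a$. We claim that
$$
F\text{ is }\Theta\alpha_jR^{1/2}\text{-flat in }B_R\text{ in the direction }\nu^j,\qquad\text{for all }R\ge1. \tag{5.3}
$$
If $R\le\theta^{-j}$, we use the hypothesis at the index $i$ such that $\theta^{i+1}<R\theta^j\le\theta^i$. If $R>\theta^{-j}$, then $\Theta\alpha_jR^{1/2}\ge1$ and there is nothing to prove.

Let $x\in B_{1/2}$ with $|x\cdot\nu^j|\le3\alpha_j$, and let $|z|\ge1/4$. By (5.3) with $R=4|z|$, the integrand of $\mathcal T(F,\nu^j,\alpha_j)$ vanishes unless $|z\cdot\nu^j|\le C\Theta\alpha_j|z|^{3/2}$. The set $F$ is a minimiser in $B_1$ for a kernel in $\mathcal K_{\delta(a)}$. For this kernel, (K1) gives
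$$
\mathcal T(F,\nu^j,\alpha_j)\le C\Theta\alpha_j\int_{1/4}^\infty k(r)r^{d-1/2}\,dr\le C\Theta\,\delta(a)\,\alpha_j .
$$
We choose $\delta(a)\le a_0$ with $C\Theta\delta(a)\le a_0$. Proposition 5.1 then applies to $F$ and extends the hypothesis to the index $j+1$.

Finally, if $r\ge r_0$ and $\theta^{j+1}<r\le\theta^j$, the statement holds with $\nu_r:=\nu^j$. ∎

## 6. Proof of the main results

We first recall three facts about nontrivial entire minimisers of local perimeters.

- **(L1)** For De Giorgi's perimeter, they are halfspaces if $d\le7$ [Si, G].
- **(L2)** For De Giorgi's perimeter, the monotone ones are halfspaces if $d\le8$ (see [G, Chapter 17] and [S1]).
- **(L3)** If $\sigma$ is elliptic, that is, $\nabla^2\sigma(\nu)$ is positive definite on $\nu^\perp$, they are halfspaces for $d=2$. The same holds for $d=3$ if $\sigma$ is also smooth, by the regularity theory of F. Almgren, R. Schoen, and L. Simon [ASS].

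Our anisotropies are elliptic, because $\nabla^2\sigma(\nu)=M(\nu)$.

A nontrivial set has nonempty boundary, so we may always assume that $0\in\partial E$. We record the following consequence of Theorem 5.2.

**Lemma 6.1.** *Let $K$ be $\delta(a_0)$-local at all large scales, and let $E$ be an entire minimiser with $0\in\partial E$. If $E$ is $a_0$-flat in $B_{R_n}$, in some direction, for a sequence $R_n\to\infty$, then $E$ is a halfspace.*

*Proof.* Fix a large $R$, and apply Theorem 5.2 to $E/R_n$ with $r=r_0=R/R_n$. We find that $E$ is $C(R/R_n)^{1/2}$-flat in $B_R$ in some direction. Letting $n\to\infty$, we see that $E$ coincides in $B_R$ with a halfspace. Since $R$ is arbitrarily large, the claim follows. ∎

*Proof of Theorem 1.4.* We use the data of Lemma 2.2(i), and we assume $0\in\partial E$. By Proposition 4.1, any sequence $E/R_n$ with $R_n\to\infty$ subconverges to an entire minimiser $E_\infty$ of $J_0$. By the last part of that proposition, $0\in\partial E_\infty$. For the same reason, if $E_\infty$ is a halfspace, then $E/R_n$ is $a_0$-flat in $B_1$ for large $n$. Lemma 6.1 yields (i). Statement (ii) follows, its last sentence being (L3). ∎

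*Proof of Theorem 1.2.* In case (a), $\sigma_K$ is a multiple of the Euclidean norm. Since monotonicity is preserved by dilations and by $L^1_{\rm loc}$ limits, the conclusion follows from the previous proof and (L1), (L2).

In case (b), we use the data of Lemma 2.2(ii), which depend only on $d$. We claim that there exists $\delta_1>0$ with the following property. If a kernel belongs to $\mathcal K_{\delta_1}$, then each of its entire minimisers with $0\in\partial E$ (monotone, if $d=8$) is $a_0$-flat in $B_1$.

Otherwise, we would have counterexamples with kernels in $\mathcal K_{\delta_n}$ and $\delta_n\to0$. By Proposition 4.1, they would subconverge to an entire minimiser of De Giorgi's perimeter with the origin on its boundary. This is a halfspace by (L1) or (L2). The last part of Proposition 4.1 then gives a contradiction.

Let $\eta$ be given by Lemma 2.2(ii) for $\delta=\delta_1\wedge\delta(a_0)$. If $K$ satisfies (b), the claim applies to $E/R$ for all large $R$. We conclude by Lemma 6.1. ∎

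*Proof of Theorem 1.5.* The convergence to $E$ follows from Lemma 2.2(i) and Proposition 4.1. If $K$ is radial and $d\le7$, then $\partial E$ is smooth in $\Omega$ by the classical regularity theory [G].

By the compactness of $Z$, it suffices to consider, along an arbitrary subsequence, points $x_n\in Z\cap\partial E_n$ converging to some $x$. We must show that $\partial E_n$ is of class $C^j$ near $x_n$ for large $n$, and that the normals converge. By Proposition 4.1, $x\in\partial E$. Let $\nu$ be the outer normal to $E$ at $x$.

Fix $a\in(0,a_0]$. As $\partial E$ is of class $C^1$ near $x$, Proposition 4.1 gives $r>0$ such that $E_n-x_n$ is $a$-flat in $B_r$ in the direction $\nu$ for large $n$. Put $F_n:=(E_n-x_n)/\varepsilon_n$. By Theorem 5.2, for every sufficiently large $R$, the set $F_n$ is $C(R\varepsilon_n/r)^{1/2}$-flat in $B_R$, in a direction within $Ca$ of $\nu$. Since $a$ and $R$ are arbitrary, $F_n$ converges in $L^1_{\rm loc}$ to $\Pi:=\{z\cdot\nu<0\}$.

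The functions $U_n:=K*\tilde\chi_{F_n}$ are of class $C^j$, and they converge to $U:=K*\tilde\chi_\Pi$ in $C^1_{\rm loc}$. The function $U$ depends only on $z\cdot\nu$. Its derivative in that variable is $-2$ times the corresponding marginal of $K$. This marginal is continuous, and it is positive at $0$ because $K\ge c\chi_{R_0S}$. Thus $\nabla U(0)$ is a negative multiple of $\nu$.

Finally, (1.1) gives $\int_AU_n\ge L_K(A;A)\ge0$ for every $A\subset F_n\cap B_1$. Hence $U_n\ge0$ a.e. in $F_n\cap B_1$ and, symmetrically, $U_n\le0$ a.e. in $B_1\setminus F_n$. For large $n$, $\nabla U_n$ does not vanish near the origin, so $F_n=\{U_n>0\}$ there. The Implicit Function Theorem shows that $\partial F_n$ is of class $C^j$ near $0$. Its outer normal $-\nabla U_n(0)/|\nabla U_n(0)|$ converges to $\nu$. ∎

## References

[AB] G. Alberti, G. Bellettini, *A non-local anisotropic model for phase transitions: asymptotic behaviour of rescaled energies*, European J. Appl. Math. 9 (1998).

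[ASS] F. Almgren, R. Schoen, L. Simon, *Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals*, Acta Math. 139 (1977).

[BP] J. Berendsen, V. Pagliari, *On the asymptotic behaviour of nonlocal perimeters*, ESAIM Control Optim. Calc. Var. 25 (2019).

[BPe] G. Barles, B. Perthame, *Discontinuous solutions of deterministic optimal stopping time problems*, RAIRO Modél. Math. Anal. Numér. 21 (1987).

[C] X. Cabré, *Calibrations and null-Lagrangians for nonlocal perimeters and an application to the viscosity theory*, Ann. Mat. Pura Appl. 199 (2020).

[CRS] L. Caffarelli, J.-M. Roquejoffre, O. Savin, *Nonlocal minimal surfaces*, Comm. Pure Appl. Math. 63 (2010).

[CSV] E. Cinti, J. Serra, E. Valdinoci, *Quantitative flatness results and BV-estimates for stable nonlocal minimal surfaces*, J. Differential Geom. 112 (2019).

[CV] L. Caffarelli, E. Valdinoci, *Regularity properties of nonlocal minimal surfaces via limiting arguments*, Adv. Math. 248 (2013).

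[DFM] F. Da Lio, N. Forcadel, R. Monneau, *Convergence of a non-local eikonal equation to anisotropic mean curvature motion. Application to dislocation dynamics*, J. Eur. Math. Soc. 10 (2008).

[dPW] M. del Pino, J. Wei, *Minimality of the Simons cone and entire minimal graphs for the fractional perimeter*, arXiv:2612.00928.

[DSTV] S. Dipierro, J. Serra, R. Tsiamis, E. Valdinoci, *Stable $s$-minimal hypersurfaces in dimensions seven and eight*, arXiv:2611.17249.

[DSV] S. Dipierro, J. Serra, E. Valdinoci, *Improvement of flatness for nonlocal phase transitions*, Amer. J. Math. 142 (2020).

[FV] A. Figalli, E. Valdinoci, *Regularity and Bernstein-type results for nonlocal minimal surfaces*, J. Reine Angew. Math. 729 (2017).

[G] E. Giusti, *Minimal Surfaces and Functions of Bounded Variation*, Birkhäuser, 1984.

[NP] M. Novaga, E. Paolini, *Fractional minimality of the Simons cone for $s$ close to 1*, arXiv:2611.32338.

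[Pa] V. Pagliari, *Asymptotic behaviour of rescaled nonlocal functionals and evolutions*, Ph.D. thesis, University of Pisa, arXiv:2004.03565.

[Pal] G. Palatucci, *A singular Lawson cone minimizing the fractional perimeter in dimension seven*, arXiv:2611.33496.

[Po] A. Ponce, *A new approach to Sobolev spaces and connections to $\Gamma$-convergence*, Calc. Var. Partial Differential Equations 19 (2004).

[S1] O. Savin, *Regularity of flat level sets in phase transitions*, Ann. of Math. 169 (2009).

[S2] O. Savin, *Rigidity of minimizers in nonlocal phase transitions*, Anal. PDE 11 (2018).

[Si] J. Simons, *Minimal varieties in Riemannian manifolds*, Ann. of Math. 88 (1968).

[SV] O. Savin, E. Valdinoci, *Regularity of nonlocal minimal cones in dimension 2*, Calc. Var. Partial Differential Equations 48 (2013).

[T] R. Tsiamis, *Stable $s$-minimal cones in $\mathbb R^3$ are flat for $s$ close to zero*, arXiv:2608.21340.
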